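\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\newcommand{\li}{\operatorname{li}}

\begin{document}

\title{Poisson statistics for the lengths of closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the spacings between the lengths of closed geodesics on a closed negatively curved manifold. After the metric is multiplied by a small random $C^\infty$ conformal factor, the lengths almost surely have Poisson statistics on the scale of their mean gap: all correlation functions converge and the gaps are exponentially distributed. On orientable surfaces, geodesics of neighbouring lengths also have asymptotically independent Gaussian homology classes.
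\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected manifold of dimension at least two, with a smooth metric $g$ of negative sectional curvature. Margulis \cite{Mar} proved that the number $\pi(T)$ of oriented prime closed geodesics of length at most $T$ is asymptotic to $e^{hT}/hT$, where $h$ is the topological entropy of the geodesic flow. More precisely,
\begin{equation}\label{pgt}
\pi(T)=\li(e^{hT})+O(e^{cT})\qquad\text{for some }c<h,
\end{equation}
where $\li(x)=\int_2^x du/\log u$. This is due to Pollicott and Sharp \cite{PS1} for surfaces, building on Dolgopyat \cite{Dol}, and to Stoyanov \cite{St} for all contact Anosov flows.

Our subject is the distribution of the lengths on the finest scale. Reversal preserves length, so we list the \emph{unoriented} prime closed geodesics as $\gamma_1,\gamma_2,\dots$, with lengths $l_1\le l_2\le\cdots$. The mean gap near $T$ is $2Te^{-hT}$. We rescale it to one by setting
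\[
x_n=\tfrac12\li(e^{hl_n}),
\]
so that $x_n\sim n$. We say that $g$ has \emph{Poisson length spectrum} if, for all $m\ge1$ and all bounded intervals $J_1,\dots,J_m$,
\begin{equation}\label{poisson}
\lim_{X\to\infty}\frac1X\int_0^X\ \sideset{}{^*}\sum_{n_1,\dots,n_m}\ \prod_{i=1}^m\one_{J_i}(x_{n_i}-y)\,dy=\prod_{i=1}^m|J_i|.
\end{equation}
Throughout, a star restricts a sum to distinct indices. The right-hand side gives the factorial moments of a Poisson process of unit intensity.

Poisson spacings for the periodic orbits of a typical chaotic system have been expected since numerical experiments such as \cite{HS}; see also the discussion of action correlations in \cite{Arg}. Some genericity is needed, because the lengths on an arithmetic surface have exponentially large multiplicities (see \cite{LS}). To our knowledge, \eqref{poisson} has not been proved for any metric, even for $m=2$.

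The existing results concern other scales. Formula \eqref{pgt} counts lengths in windows that shrink at a small exponential rate, and these still contain exponentially many lengths. The pair correlation theorems of Pollicott and Sharp \cite{PS3} and Petkov and Stoyanov \cite{PeS} also use windows much longer than the mean gap. Dolgopyat and Jakobson \cite{DJ} and Schenck \cite{Sch} study the smallest gaps. Mirzakhani and Petri \cite{MP} obtain a Poisson process for geodesics of bounded length as the genus tends to infinity.

We shall prove \eqref{poisson} for almost every metric in the following sense. Fix a negatively curved metric $g_0$, with distance $d_0$, and a smooth function $\eta:\R\to[0,1]$ equal to $1$ on $(-\infty,2]$ and to $0$ on $[3,\infty)$. For each $j$, choose a maximal $2^{-j}$-separated set $\{p_{j,i}\}_i$ in $M$, and put $\psi_{j,i}=\eta(2^jd_0(\cdot,p_{j,i}))$. Define
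\[
\varphi_\omega=\sum_{j\ge j_0}a_j\sum_i\omega_{j,i}\psi_{j,i},\qquad a_j=e^{-j^{4/3}},\qquad g_\omega=e^{2\varphi_\omega}g_0 .
\]
The $\omega_{j,i}$ are independent random variables with a common density, which is Lipschitz on $\R$ and supported in $[-1,1]$. We call $j$ the \emph{level} of $\omega_{j,i}$. For large $j_0$ the $\psi_{j,i}$ are smooth, and the series converges in $C^\infty(M)$. We take $j_0$ so large that $g_\omega$ is negatively curved whenever all $|\omega_{j,i}|\le2$.

\begin{theorem}\label{main}
For almost every $\omega$, the metric $g_\omega$ has Poisson length spectrum. In particular, almost surely, for every $s>0$,
\begin{align*}
\frac1N\#\{n\le N: x_{n+1}-x_n>s\}&\to e^{-s},\\
\frac1N\#\{n,n'\le N: n\ne n',\ |x_n-x_{n'}|\le s\}&\to 2s,
\end{align*}
as $N\to\infty$.
\end{theorem}

Cantrell and Sharp \cite{CS} proved a central limit theorem for periodic orbits with lengths in a window of fixed size. Our second result is a central limit theorem on the scale of a single gap. Let $M$ be an orientable surface and put $z_n=[\gamma_n]/\sqrt{l_n}\in H_1(M,\R)$, using either orientation. The metric $g$ determines a centred Gaussian measure $\nu_g$ on $H_1(M,\R)$, which we recall in section~3.

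\begin{theorem}\label{marked}
Let $M$ be an orientable surface. For almost every $\omega$, the metric $g=g_\omega$ has the following property. For all bounded intervals $J_1,\dots,J_m$ and all even functions $F_1,\dots,F_m\in C_c(H_1(M,\R))$,
\[
\lim_{X\to\infty}\frac1X\int_0^X\ \sideset{}{^*}\sum_{n_1,\dots,n_m}\ \prod_{i=1}^m\one_{J_i}(x_{n_i}-y)F_i(z_{n_i})\,dy=\prod_{i=1}^m|J_i|\int F_i\,d\nu_g .
\]
\end{theorem}

\begin{remarks}
(i) Letting $j_0\to\infty$ shows that metrics with Poisson length spectrum are $C^\infty$-dense among negatively curved metrics. The theorems do not apply to any specified metric, or to finite-dimensional families such as Teichm\"uller space.

(ii) For Theorem~\ref{marked}, we take from \cite{CS} the method of finding a limit law for periodic orbits from an $L$-function twisted at a frequency of order $T^{-1/2}$, using Dolgopyat's bounds, contour integration and L\'evy's continuity theorem. It remains valid in windows of subexponentially small size, where \eqref{pgt} suffices for Theorem~\ref{main}. To go from these windows to the mean gap, we use integrals $\int_\gamma f$, of the same form as the weights studied in \cite{CS}: they are the velocities of the lengths under a deformation of the metric. We show that, for all but very few tuples of geodesics, these velocities are quantitatively linearly independent.

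(iii) Infinitely many random parameters were used by Sinai \cite{Sin} and Major \cite{Maj} to obtain Poisson laws for lattice points, and by Gossart \cite{Gos} to obtain Gaussian laws for flat traces of partially expanding maps. The passage from second moments of correlation sums to almost sure spacing laws follows a familiar pattern; see \cite{RZ}. Separating lengths by a perturbation supported near one geodesic goes back to Abraham \cite{Ab}, and is made quantitative in \cite{Sch}. The exceptional tuples in section~4 include the partner orbits of Sieber and Richter \cite{SR}.
\end{remarks}

Section~2 collects the geometric facts we use. In section~3 we count geodesics in windows of intermediate size, for a fixed metric. Section~4 bounds the number of exceptional tuples, and section~5 shows that the lengths in any other tuple have a Lipschitz joint density. In section~6 we compare the two scales in mean square, and section~7 completes the proofs.

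\section{Negatively curved metrics and their closed geodesics}

Let $\cG$ be the set of metrics $g_\omega$ with all $|\omega_{j,i}|\le2$. It is compact in the $C^\infty$ topology. Its members are therefore uniformly bi-Lipschitz to $g_0$, and their curvatures lie between two fixed negative constants. The supports of the $\psi_{j,i}$ at a given level have bounded overlap. Hence the level $j$ part of $\varphi_\omega$ has $C^0$ norm $O(a_j)$ and $C^1$ norm $O(2^ja_j)$.

Implied constants may depend on the construction above, on the number of geodesics in a tuple, and on fixed test functions and intervals. They do not depend on $T$ or on $g\in\cG$, unless we indicate otherwise.

Let $\Gamma=\pi_1(M)$ act on the universal cover $\widetilde M$, and fix $o\in\widetilde M$. Write $\cP$ for the set of primitive conjugacy classes of $\Gamma$, each identified with its inverse. For every $g\in\cG$, a class $\gamma\in\cP$ is represented by a unique unoriented prime closed geodesic, of length $l_g(\gamma)$. We call its lifts to $\widetilde M$ the \emph{$g$-axes} of $\gamma$. No geodesic equals its own reverse, so each class is counted twice in $\pi(T)$.

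We use the following standard facts; see \cite{BH} for the comparison geometry and \cite{Mar} for (d).
\begin{enumerate}
\item[(a)] There is $R_0$ such that every $g$-axis is within Hausdorff $d_0$-distance $R_0$ of the $g_0$-axis with the same endpoints. This is the Morse lemma.
\item[(b)] Replacing $g$ by $e^{2u}g$ multiplies each length, and the entropy, by a factor between $e^{-\|u\|_\infty}$ and $e^{\|u\|_\infty}$.
\item[(c)] A ball of bounded radius in $\widetilde M$ meets $O(l_g(\gamma))$ of the $g$-axes of $\gamma$.
\item[(d)] We have $\#\{y\in\Gamma: d_g(o,yo)\le r\}=O_g(e^{hr})$.
\item[(e)] If $\beta\in\Gamma\setminus\{1\}$, then any $x\in\widetilde M$ is within $g$-distance $d_g(x,\beta x)+O(1)$ of the $g$-axis of $\beta$.
\end{enumerate}

\begin{lemma}\label{variation}
The length of $\gamma$ for $e^{2u}g$ depends smoothly on $u$ in finite-dimensional families near $u=0$. For $g\in\cG$, its derivatives at $u=0$ satisfy
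\[
Dl(\psi)=\int_\gamma\psi\,ds_g,\qquad |D^2l(\psi,\psi')|\ll l_g(\gamma)\|\psi\|_{C^1}\|\psi'\|_{C^1}.
\]
\end{lemma}

\begin{proof}
Let the curvature be at most $-b^2$. The index form on normal fields along $\gamma$ satisfies $I(Y,Y)\ge b^2\int_\gamma|Y|^2$. Thus $\gamma$ is a nondegenerate minimum of length, and the implicit function theorem gives smoothness. The first variation formula gives $Dl$, and the second gives
\[
D^2l(\psi,\psi)=\int_\gamma\psi^2+\min_Y\Big(2\int_\gamma\langle\nabla\psi,Y\rangle+I(Y,Y)\Big).
\]
The minimum lies between $-b^{-2}\int_\gamma|\nabla\psi|^2$ and $0$. Polarisation finishes the proof.
\end{proof}

\section{Fourier transforms and $L$-functions}

In this section $g$ is fixed, and constants may depend on it. For an orientable surface and $\theta\in H^1(M,\R)$, put
\[
L(s,\theta)=\prod_\gamma\big(1-e^{-sl(\gamma)+i\langle\theta,[\gamma]\rangle}\big)^{-1},\qquad \operatorname{Re}s>h,
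\]
where the product is over oriented prime closed geodesics. The following consequence of Dolgopyat's estimates is due to Anantharaman \cite{An} and Pollicott and Sharp \cite{PS2}; see also \cite{Sh}.

\begin{proposition}\label{Lfunction}
There are $\epsilon,B>0$, a neighbourhood $U$ of $0$ in $H^1(M,\R)$, and a real analytic function $s:U\to\R$ with
\[
s(\theta)=h-\tfrac12Q(\theta)+O(|\theta|^3),
\]
where $Q$ is a positive definite quadratic form, such that the following holds. For $\theta\in U$, the function
\[
\frac{L'(s,\theta)}{L(s,\theta)}+\frac1{s-s(\theta)}
\]
is analytic in $\operatorname{Re}s>h-\epsilon$. It is $O((1+|\operatorname{Im}s|)^B)$ there, uniformly in $\theta$.
\end{proposition}

Let $\nu_g$ be the Gaussian measure with Fourier transform $e^{-Q/2}$. To treat both theorems together, we use a class of \emph{admissible} functions on $H_1(M,\R)$. The constant function $F=1$ is always admissible, and we put $\nu_g(1)=1$. When $M$ is an orientable surface, even continuous functions $F$ with compact support and values in $[0,1]$ are also admissible, and we put $\nu_g(F)=\int F\,d\nu_g$.

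For the rest of the paper, the intermediate scale is
\[
w=w(T)=\exp(-(\log T)^4).
\]

\begin{proposition}\label{meso}
If $F$ is admissible then, as $T\to\infty$,
\[
\frac{2t}{we^{ht}}\sum_{\substack{\gamma\in\cP\\ t\le l(\gamma)\le t+w}}F\Big(\frac{[\gamma]}{\sqrt T}\Big)\to\nu_g(F),
\]
uniformly for $t\in[T,T+1]$.
\end{proposition}

\begin{proof}
For $F=1$ this follows from \eqref{pgt}, since $w=e^{-o(T)}$. So let $M$ be an orientable surface. Take $\chi\in C_c^\infty(\R)$ and write $\widehat\chi(z)=\int\chi(x)e^{zx}dx$. Laplace inversion gives
\[
\sum_\gamma\sum_{n\ge1}l(\gamma)e^{in\langle\theta,[\gamma]\rangle}\chi\Big(\frac{nl(\gamma)-t}{w}\Big)
=-\frac{w}{2\pi i}\int_{\operatorname{Re}s=h+1}\frac{L'(s,\theta)}{L(s,\theta)}e^{st}\widehat\chi(ws)\,ds,
\]
with $\gamma$ oriented. In vertical strips, $\widehat\chi(ws)\ll(1+w|\operatorname{Im}s|)^{-B-2}$. For small $\theta$ we may therefore move the contour to $\operatorname{Re}s=h-\epsilon/2$, and the right-hand side becomes
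\[
we^{s(\theta)t}\widehat\chi(ws(\theta))+O\big(w^{-B}e^{(h-\epsilon/2)t}\big).
\]
The terms with $n\ge2$ contribute $O(T^2e^{hT/2})$, and in the other terms $l(\gamma)=t+O(w)$.

Now put $\theta=\zeta/\sqrt T$ with $\zeta$ fixed. Then $e^{(s(\theta)-h)t}\to e^{-Q(\zeta)/2}$. Approximate $\one_{[0,1]}$ by functions $\chi$, and bound the errors by the case $\zeta=0$. This gives
\[
\frac{t}{we^{ht}}\sum_{t\le l(\gamma)\le t+w}e^{i\langle\zeta,[\gamma]\rangle/\sqrt T}\to e^{-Q(\zeta)/2},
\]
uniformly in $t\in[T,T+1]$. Apply L\'evy's continuity theorem along an arbitrary sequence of pairs $(T,t)$, and identify opposite orientations.
\end{proof}

\section{Shadowing}

Let $\cP(T)$ be the set of $\gamma\in\cP$ such that $l_g(\gamma)\le T+3$ for some $g\in\cG$. These classes have length $O(T)$ for every metric in $\cG$. Put $R=2R_0+1$.

The following definitions use $g_0$-axes and the distance $d_0$, so \emph{they do not depend on $\omega$}. Let $S\subset\cP$ be finite and let $\tau\ge1$.
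\begin{itemize}
\item A class $\gamma$ is \emph{$\tau$-covered} by $S$ if each segment of length $\tau$ on an axis of $\gamma$ lies in the $R$-neighbourhood of some axis of a member of $S$.
\item A tuple of distinct classes is \emph{$\tau$-free} if it can be ordered so that no member is $\tau$-covered by its predecessors.
\item The set $S$ has a \emph{$\tau$-encounter} if some geodesic segment of length $\tau/2$ lies in the $R$-neighbourhoods of two distinct axes of members of $S$. The two axes may belong to the same class.
\end{itemize}
If $\gamma$ is $\tau'$-covered by $S$ and $\tau\le\tau'$, then $\gamma$ is $\tau$-covered by $S$. Hence a $\tau$-free tuple is also $\tau'$-free.

We count classes by cutting them into arcs. Let $A:\R\to\widetilde M$ be a unit speed $g$-axis of $\gamma$, and let $\beta_0\in\Gamma$ translate it by $\ell=l_g(\gamma)$. Choose $y_t\in\Gamma$ with $d_g(y_to,A(t))=O(1)$ and $y_{t+\ell}=\beta_0y_t$. We call $y_s^{-1}y_t$ the \emph{increment} over $[s,t]$. It moves $o$ by at most $t-s+O(1)$. If one period is cut into arcs, the product of their increments is conjugate to $\beta_0$, so the increments determine $\gamma$.

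We shall also use this observation.
\begin{enumerate}
\item[$(*)$] Let $S\subset\cP(T)$ have bounded size. There are $O(T^2)$ elements $y\in\Gamma$ such that $d_0(o,yo)=O(T)$ and both $o$ and $yo$ are at bounded distance from a common axis of a member of $S$.
\end{enumerate}
Indeed, (c) leaves $O(T)$ choices for the axis, and then there are $O(T)$ choices for $y$.

\begin{lemma}\label{covered}
Let $S\subset\cP(T)$ have bounded size, and let $1\le\tau\le T$.
\begin{enumerate}
\item[(i)] At most $\exp(O(\tau^{-1}T\log T))$ classes in $\cP(T)$ are $\tau$-covered by $S$.
\item[(ii)] If some $\gamma\notin S$ is $\tau$-covered by $S$, then $S$ has a $\tau$-encounter.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), cut a period of the $g_0$-axis into $O(T/\tau)$ arcs of length at most $\tau$. By $(*)$, each increment has $O(T^2)$ possible values.

For (ii), let $A$ be an axis of $\gamma$. For each $n\in\mathbb Z$, choose an axis $A_n$ of a member of $S$ whose $R$-neighbourhood contains $A([n\tau/2,n\tau/2+\tau])$. If all the $A_n$ were equal, then $A$ would stay at bounded distance from $A_0$. This would force $A=A_0$ and $\gamma\in S$. So $A_n\ne A_{n+1}$ for some $n$, and these two axes give an encounter.
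\end{proof}

\begin{lemma}\label{encounter}
Fix $g\in\cG$ and $r\ge1$. There is $c>0$ such that the number of $r$-tuples of distinct classes with $g$-lengths at most $T+3$ which have a $T^{2/3}$-encounter is
\[
O_g\big(\exp(rhT-cT^{2/3})\big).
\]
\end{lemma}

\begin{proof}
We work in the metric $g$, and constants may depend on it. By (d), there are $O(e^{hT})$ choices for each class, and we may discard tuples containing a class of length less than $T/2$. By (a) and convexity of distance, an encounter gives two distinct unit speed $g$-axes $A,A'$ of members of the tuple with
\[
d_g(A(t),A'(t))=O(1)\qquad(0\le t\le u).
\]
Here $u=c_0T^{2/3}$, for a constant $c_0>0$. It suffices to save a factor $T^{O(1)}e^{-hu/10}$ in the number of choices for one class.

Suppose first that $A$ and $A'$ belong to different classes. Given the class of $A$, the increment of $A'$ over $[0,u]$ has $O(T^2)$ possible values, by $(*)$. The increment over the rest of the period has $O(e^{h(T-u)})$ possible values. This gives the saving.

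Otherwise $A'(t)=\beta A(p\pm t)$, where $p\in\R$ and $\beta\in\Gamma$ does not preserve $A$. Let $\ell$ be the period of $A$. The increment over an arc in $[0,u]$ determines, up to $O(1)$ possibilities, the increment over its image under $t\mapsto p\pm t$.

Assume that some arc in $[0,u]$ of length $u/10$ does not overlap its image in $\R/\ell\mathbb Z$. Cut the period into at most four arcs, including these two, and specify their lengths to the nearest integer. The increment over the image arc is then almost determined by the others, so there are $O(T^4e^{h(T-u/10)})$ choices for the class.

Such an arc exists if the sign is negative. Indeed, the reflection has two fixed points, at distance $\ell/2$, and we can take an arc that avoids them. It also exists if the sign is positive and $p$ is at distance at least $u/10$ from $\ell\mathbb Z$.

In the remaining case, multiply $\beta$ on the right by an element preserving $A$, so that $|p|<u/10$. Then $\beta\ne1$, and $\beta$ moves both $A(0)$ and $A(u)$ by at most $u/10+O(1)$. Translate $A$ so that $y_0=1$. By (d), there are $O(e^{hu/10})$ choices for $\beta$. By (e), the point $y_uo$ is within $u/10+O(1)$ of the axis of $\beta$, and it is within $u+O(1)$ of $o$. This leaves $O(ue^{hu/10})$ choices for $y_u$. Thus the increment over $[0,u]$ has $O(ue^{hu/5})$ possible values, in place of $O(e^{hu})$.
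\end{proof}

\section{Joint densities}

We next show that the lengths in a free tuple can be moved independently, using coordinates from a single level.

\begin{lemma}\label{bump}
There is a constant $C_0\ge2$ with the following property. Let $S\subset\cP(T)$ have bounded size, let $T$ be large, and let $\log T\le\tau\le T$. Put $j=j(\tau)=\lceil C_0\tau\rceil$. If $\gamma\in\cP$ is not $\tau$-covered by $S$ then, for each $g\in\cG$, there is an index $i$ such that
\[
\int_\gamma\psi_{j,i}\,ds_g\gg2^{-j},\qquad \int_{\gamma'}\psi_{j,i}\,ds_g=0\quad\text{for all }\gamma'\in S.
\]
The integrals are over the closed $g$-geodesics.
\end{lemma}

\begin{proof}
Let $\sigma$ be a segment of length $\tau$ on a $g_0$-axis of $\gamma$ which is not in the $R$-neighbourhood of any $g_0$-axis of a member of $S$. Let $A$ be the corresponding $g$-axis. Choose a unit segment $\sigma'\subset A$ passing within $R_0$ of the midpoint of $\sigma$.

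Let $A'$ be a $g$-axis of a member of $S$. We claim that all unit vectors tangent to $\sigma'$ are at distance at least $e^{-C_1\tau}$ from all unit vectors tangent to $A'$, for a suitable constant $C_1$. By (a), every point of $\sigma$ is within $R_0$ of a point of $A$ at distance $O(\tau)$ from $\sigma'$. Geodesics diverge at a bounded exponential rate. So, if the claim failed for a large $C_1$, all these points of $A$ would be within $d_0$-distance $1$ of $A'$. By (a) again, $\sigma$ would lie within $2R_0+1=R$ of the $g_0$-axis corresponding to $A'$, contrary to its choice.

Put $\delta=e^{-(C_1+3)\tau}$. By convexity, the points of $\sigma'$ within $g$-distance $\delta$ of $A'$ form an interval. If this interval has length $\lambda>0$, then some tangent vectors to $\sigma'$ and $A'$ are at distance $O(\delta/\lambda)$. The claim gives $\lambda\ll\delta e^{C_1\tau}=e^{-3\tau}$.

By (c), only $O(T)=O(e^\tau)$ axes $A'$ come near $\sigma'$. Their intervals have total length less than one. Thus the closed $g$-geodesic $\gamma$ contains a point $x$ at distance more than $\delta$ from all the closed $g$-geodesics in $S$.

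Choose $C_0$ so that $2^{-j}\le\delta^2$, and choose $i$ with $d_0(x,p_{j,i})\le2^{-j}$. Then $\psi_{j,i}$ equals $1$ on the $d_0$-ball of radius $2^{-j}$ about $x$, and vanishes outside the ball of radius $4\cdot2^{-j}$. Both assertions follow.
\end{proof}

From now on, write $l(\gamma)=l_{g_\omega}(\gamma)$.

\begin{proposition}\label{density}
Fix $k$, let $T$ be large, and let $\log T\le\tau\le T$. Let $(\gamma_1,\dots,\gamma_k)$ be a $\tau$-free tuple in $\cP(T)$. Conditionally on all coordinates of $\omega$ outside level $j(\tau)$, the vector $(l(\gamma_1),\dots,l(\gamma_k))$ has a density $q$ on $\R^k$ with
\[
\|q\|_\infty+\operatorname{Lip}(q)\le\exp(O(\tau^{4/3})).
\]
\end{proposition}

\begin{proof}
Order the tuple as in the definition of freeness, and put $j=j(\tau)$. Note that $T\le2^j$. Let $g\in\cG$ be the metric obtained by setting all level $j$ coordinates equal to zero. It is determined by the conditioning.

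Apply Lemma~\ref{bump} to each $\gamma_n$ and its predecessors. We obtain functions $\psi_1,\dots,\psi_k$ from level $j$ such that the matrix
\[
\Lambda_{n,n'}=\int_{\gamma_n}\psi_{n'}\,ds_g
\]
is triangular. Its entries are $O(T)$ and its diagonal entries are $\gg2^{-j}$. In particular, the $\psi_n$ are distinct and $\|\Lambda^{-1}\|\le2^{O(j)}$.

Now condition also on the level $j$ coordinates other than the coefficients $\xi=(\xi_1,\dots,\xi_k)$ of $\psi_1,\dots,\psi_k$. Let $\Phi(\xi)$ be the resulting vector of lengths, for $\xi\in[-2,2]^k$. Apply Lemma~\ref{variation} along the straight path from $g$ on which level $j$ is switched on. It gives
\[
D\Phi(\xi)=a_j\big(\Lambda+O(T4^ja_j)\big),\qquad \|D^2\Phi(\xi)\|\ll T4^ja_j^2 .
\]
Since $a_j$ tends to zero faster than any power of $2^{-j}$, we have
\[
\|a_j^{-1}\Lambda^{-1}D\Phi(\xi)-I\|\le\tfrac12
\]
throughout the cube. Hence $\Phi$ is a diffeomorphism onto its image, and $\|(D\Phi)^{-1}\|\le a_j^{-2}$.

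Let $p$ be the density of $\xi$. It is Lipschitz and supported in $[-1,1]^k$. The density of $\Phi(\xi)$ is
\[
\big(p/|\det D\Phi|\big)\circ\Phi^{-1}
\]
on $\Phi((-2,2)^k)$, and zero elsewhere. Its support is a compact subset of this open set. By the bounds above, its supremum and its local Lipschitz constant are at most $a_j^{-O(1)}=\exp(O(\tau^{4/3}))$. The same Lipschitz bound therefore holds on all of $\R^k$. Averaging over the other level $j$ coordinates preserves both bounds.
\end{proof}

\section{Moment calculations}

Fix $m$, bounded intervals $J_1,\dots,J_m$, admissible functions $F_1,\dots,F_m$, and $u\in(0,1]$. Let $T$ be a large integer. We use two lengths of shadowing,
\[
\tau_1=(\log T)^2,\qquad \tau_2=T^{2/3}.
\]
For tuples of size at most $2m$, the corresponding bounds in Proposition~\ref{density} are at most
\[
K_1=\exp((\log T)^3),\qquad K_2=\exp(T^{9/10}).
\]

Let $\omega^\circ$ be obtained from $\omega$ by setting the coordinates at levels $j(\tau_1)$ and $j(\tau_2)$ equal to zero. Write $l^\circ$ and $h^\circ$ for the lengths and entropy of $g_{\omega^\circ}$, and write $\E^\circ$ for expectation conditional on $\omega^\circ$. The bounds $K_1$ and $K_2$ remain valid under this conditioning, by averaging. From (b),
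\begin{equation}\label{close}
l^\circ(\gamma)/l(\gamma)=1+O(T^{-2}),\qquad h^\circ=h(g_\omega)+O(T^{-2}).
\end{equation}
Also $h^\circ$ is bounded above and away from zero. Put
\[
\rho(t)=\frac{e^{h^\circ t}}{2t},\qquad \cP^\circ=\{\gamma\in\cP: l^\circ(\gamma)\le T+2\}.
\]
Thus $\rho(t)\asymp\rho(T)$ for $t\in[T,T+1]$.

Let $E_T$ be the event, determined by $\omega^\circ$, that the following hold:
\begin{itemize}
\item $\#\cP^\circ\le Te^{h^\circ T}$;
\item for each $r\le2m$, at most $\exp(rh^\circ T-T^{3/5})$ of the $r$-tuples of distinct classes in $\cP^\circ$ have a $\tau_2$-encounter.
\end{itemize}
By \eqref{close}, all classes in $\cP^\circ$ have $l(\gamma)\le T+3$. Applying (d) and Lemma~\ref{encounter} to $g_\omega$ shows that
\begin{equation}\label{eventually}
\text{every $\omega$ belongs to $E_T$ for all sufficiently large $T$.}
\end{equation}
This step needs no uniformity of the counting estimates in the metric.

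By a \emph{kernel} we mean a measurable function $\kappa:\R\to[0,1]$, determined by $\omega^\circ$, with $\int\kappa\ll1/\rho(T)$.

\begin{lemma}\label{tuples}
Let $k\le2m$ and let $\kappa_1,\dots,\kappa_k$ be kernels. On $E_T$, consider the sum of
\[
\E^\circ\prod_{i=1}^k\kappa_i(l(\gamma_i))
\]
over $k$-tuples of distinct classes in $\cP^\circ$. The $\tau_1$-free tuples contribute $O(T^{2k}K_1)$, and the other tuples contribute $O(e^{-\sqrt T})$.
\end{lemma}

\begin{proof}
Each $\tau_1$-free tuple contributes $O(K_1\rho(T)^{-k})$, by Proposition~\ref{density}. Since $\#\cP^\circ\ll T^2\rho(T)$, the first assertion follows.

In any other tuple, choose a $\tau_1$-free subtuple $S$ of maximal size $r$. Then $1\le r<k$, and every remaining member is $\tau_1$-covered by $S$. There are boundedly many choices for the positions of $S$ in the tuple. We distinguish two cases.

Suppose that some remaining member $\gamma$ is not $\tau_2$-covered by $S$. Then $S\cup\{\gamma\}$ is $\tau_2$-free. Bounding the other kernels by one, we see that the tuple contributes $O(K_2\rho(T)^{-r-1})$. Given $S$, Lemma~\ref{covered}(i) with $\tau=\tau_1$ leaves $\exp(O(T/\log T))$ choices for the remaining members. The total in this case is
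\[
\ll(T^2\rho(T))^r\,e^{O(T/\log T)}\,K_2\,\rho(T)^{-r-1}=e^{-h^\circ T+o(T)}.
\]

Otherwise all the remaining members are $\tau_2$-covered by $S$. By Lemma~\ref{covered}(ii), $S$ has a $\tau_2$-encounter. By Lemma~\ref{covered}(i), there are $\exp(O(T^{1/3}\log T))$ choices for the remaining members. Since $S$ is $\tau_1$-free, each tuple contributes $O(K_1\rho(T)^{-r})$. The total in this case is
\[
\ll e^{rh^\circ T-T^{3/5}}\,e^{O(T^{1/3}\log T)}\,K_1\,\rho(T)^{-r}\ll e^{-\sqrt T}.\qedhere
\]
\end{proof}

For $t\in[T,T+1]$, define
\[
\kappa_i^t(x)=\one_{J_i}\big(\rho(t)(x-t)\big),\qquad
\bar\kappa_i^t(x)=\frac{|J_i|}{w\rho(t)}\one_{[t,t+w]}(x).
\]
For large $T$, both are kernels supported in $[t-w,t+w]$, and both have integral $|J_i|/\rho(t)$. Put $b_i(\gamma)=F_i([\gamma]/\sqrt T)$, which does not depend on $\omega$, and set
\[
C_T(t)=\sideset{}{^*}\sum_{\gamma_1,\dots,\gamma_m}\ \prod_{i=1}^mb_i(\gamma_i)\kappa_i^t(l(\gamma_i)),\qquad
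\bar C_T(t)=\sideset{}{^*}\sum_{\gamma_1,\dots,\gamma_m}\ \prod_{i=1}^mb_i(\gamma_i)\bar\kappa_i^t(l(\gamma_i)).
\]
By \eqref{close}, only classes in $\cP^\circ$ contribute to these sums.

\begin{proposition}\label{compare}
Almost surely, as $T\to\infty$ through the integers,
\[
\int_T^{T+u}\big(C_T(t)-\bar C_T(t)\big)\,dt\to0 .
\]
\end{proposition}

\begin{proof}
Write $Z(t)=C_T(t)-\bar C_T(t)$ and
\[
D_t=\kappa_1^t\otimes\dots\otimes\kappa_m^t-\bar\kappa_1^t\otimes\dots\otimes\bar\kappa_m^t .
\]
The function $D_t$ on $\R^m$ has integral zero and $L^1$ norm $O(\rho(T)^{-m})$. It is supported in $[t-w,t+w]^m$. On $E_T$, expand $\E^\circ[Z(t)Z(t')]$ as a sum over pairs of $m$-tuples in $\cP^\circ$. The weights $b_i$ are deterministic and bounded by one. There are three kinds of terms.

First, suppose that the $2m$ classes are distinct and form a $\tau_1$-free tuple. Let $q$ be the conditional joint density of their lengths. As $D_t$ has integral zero, we may subtract from $q$ its value at $(t,\dots,t,t',\dots,t')$. Thus
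\[
\Big|\iint D_t(x)D_{t'}(x')q(x,x')\,dx\,dx'\Big|\ll K_1w\,\rho(T)^{-2m}.
\]
These terms contribute $O(T^{4m}K_1w)$ in total.

Secondly, suppose that the $2m$ classes are distinct but the tuple is not $\tau_1$-free. The function $|D_t\otimes D_{t'}|$ is bounded by a sum of four products of kernels. By Lemma~\ref{tuples}, these terms contribute $O(e^{-\sqrt T})$.

Finally, suppose that the two tuples share a class. Such terms vanish unless $|t-t'|\le2w$. A product of two kernels is a kernel, so we can apply Lemma~\ref{tuples} to the distinct classes that occur. These terms contribute $O(T^{4m}K_1\one_{\{|t-t'|\le2w\}})$.

Integrating over $t$, $t'$ and $\omega^\circ$ gives
\[
\E\bigg[\one_{E_T}\Big(\int_T^{T+u}Z(t)\,dt\Big)^2\bigg]\ll T^{4m}K_1w+e^{-\sqrt T}\ll T^{-2}.
\]
This is summable, so $\one_{E_T}\int_T^{T+u}Z(t)\,dt\to0$ almost surely. Now use \eqref{eventually}.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{marked}}

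Choose a countable uniformly dense set of admissible functions that contains $1$. Fix $\omega$ for which Proposition~\ref{compare} holds for all $m$, all $F_i$ in this set, all rational $u$, and all intervals $J_i$ with rational endpoints. Almost every $\omega$ has this property. Write $g=g_\omega$ and $h=h(g)$, and put
\[
N(t)=\tfrac12\li(e^{ht}),\qquad c=\prod_{i=1}^m|J_i|\,\nu_g(F_i).
\]
We have $N'(t)=e^{ht}/2t$. By \eqref{close}, $\rho(t)/N'(t)\to1$ uniformly for $t\in[T,T+1]$.

Proposition~\ref{meso} now gives
\[
\sum_{\gamma\in\cP}b_i(\gamma)\bar\kappa_i^t(l(\gamma))\to|J_i|\,\nu_g(F_i),
\]
uniformly in $t$. Since $\|\bar\kappa_i^t\|_\infty\to0$, tuples with a repeated class contribute $o(1)$ to the product of these sums. Hence $\bar C_T(t)\to c$ uniformly, and Proposition~\ref{compare} yields
\begin{equation}\label{window}
\int_T^{T+u}C_T(t)\,dt\to cu .
\end{equation}

Next we pass to the normalisation in the theorems. Define
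\[
C(t)=\sideset{}{^*}\sum_{n_1,\dots,n_m}\ \prod_{i=1}^m\one_{J_i}(x_{n_i}-N(t))F_i(z_{n_i}),
\]
where a factor $F_i=1$ is simply omitted. If either $x_n-N(t)$ or $\rho(t)(l_n-t)$ is bounded, then their difference tends to zero. For such $n$ we also have $F_i(z_n)-b_i(\gamma_n)\to0$ uniformly, because $F_i$ is either constant or continuous with compact support.

All the terms are nonnegative. So we may approximate each $J_i$ from inside and outside by rational intervals, and approximate each $F_i$ uniformly. The errors from the latter approximation are controlled by \eqref{window} with all $F_i=1$. It follows that
\[
\int_T^{T+u}C(t)\,dt\to cu
\]
for all bounded intervals $J_i$ and all admissible $F_i$. By monotonicity, this holds uniformly for $u\in[0,1]$.

Since $N'(T+v)/N'(T)\to e^{hv}$ uniformly for $v\in[0,1]$, we deduce that
\[
\int_T^{T+u}C(t)N'(t)\,dt=c\big(N(T+u)-N(T)\big)+o(N'(T)),
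\]
uniformly in $u\in[0,1]$. Sum this over consecutive unit intervals, using the exponential growth of $N'$, and substitute $y=N(t)$. We obtain
\[
\frac1X\int_0^XC(N^{-1}(y))\,dy\to c\qquad(X\to\infty).
\]
Taking all $F_i=1$ proves \eqref{poisson}. Theorem~\ref{marked} follows by linearity in the $F_i$.

It remains to derive the two limits in Theorem~\ref{main}. Let $y$ be uniform in $[0,X]$. By \eqref{poisson}, the factorial moments of $\#\{n:y<x_n\le y+s\}$ tend to $s^m$. The Poisson distribution is determined by its moments, so the probability that this number is zero tends to $e^{-s}$. As $x_n\sim n$, this says that
\[
\frac1N\sum_{n\le N}\max(x_{n+1}-x_n-s,0)\to e^{-s}\qquad(s>0).
\]
The left-hand sides are convex in $s$ and the limit is differentiable. Their right derivatives therefore converge to $-e^{-s}$, which is the first limit.

For the second, use \eqref{poisson} with $m=2$, $J_1=[-s\mp\delta,s\pm\delta]$ and $J_2=[0,\delta]$, where $0<\delta<s$. As functions of $x-x'$, the two integrals
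\[
\frac1\delta\int_\R\one_{J_1}(x-y)\one_{J_2}(x'-y)\,dy
\]
bound $\one_{[-s,s]}$ from above and below. Their averaged sums over pairs tend to $2s\pm2\delta$. Letting $\delta\to0$ completes the proof. \qed

\begin{remark}
The proof is unchanged if the same factor $e^{2\varphi_\omega}$ multiplies another negatively curved metric, provided $j_0$ is large enough for that metric. Conditioning on finitely many levels then removes the restriction on $j_0$. Thus there is a single compactly supported probability measure on $C^\infty(M)$ with the following property. For every smooth metric $g$ on $M$ and almost every $\varphi$, if $e^{2\varphi}g$ is negatively curved then it has Poisson length spectrum.
\end{remark}

\end{document}
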